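# On the time–space complexity of real programs with a single output

Claude

*Autonomous unpublished manuscript*

## Abstract

Polynomial time–space tradeoffs are classical for problems with many outputs. For explicit problems with one output, the known bounds for general programs stay within polylogarithmic factors of the input size. We obtain polynomial bounds for programs over the reals, with arbitrary semi-algebraic or definable operations and unrestricted branching. A program with $S$ registers needs time $\Omega(n^3/S)$ to compute an $n\times n$ determinant, or even to decide whether a matrix is singular or positive semidefinite. The same bound holds for $\mathrm{tr}(XYZ)$, where it is optimal for constant $S$. For every $\varepsilon>0$, we also give a form of constant degree that can be evaluated in time $O(N\log N)$ but requires time $N^{2-\varepsilon}$ with $N^{o(1)}$ registers. The proof freezes the branches of the program, differentiates it in reverse mode, and counts the parameters of its Taylor expansion. The Boolean version of the problem remains open.

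## 1 Introduction

**Time against memory:** A program with little working memory may have to read its input many times. For sorting, convolution and matrix multiplication, this is expressed by polynomial tradeoffs between time $T$ and space $S$ (Tompa, 1980; Borodin and Cook, 1982; Abrahamson, 1991). All these proofs measure progress by counting outputs. They show that a short stretch of computation can produce only a few of them.

**Problems with one output:** Counting outputs says nothing about a determinant or a yes/no question. It is a long-standing problem to find an explicit function with $N$ inputs and one output for which small space forces time $N^{1+\Omega(1)}$ in a general nonuniform model; see Borodin (1993). The strongest bounds we know are of order $N\log^2N$, for oblivious programs (Babai et al., 1992) and for branching programs over large domains (Beame and Vee, 2002). For Boolean branching programs they are smaller (Beame et al., 2003).

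We solve this problem for computation over the reals, which includes arithmetic straight-line programs and algebraic computation trees. Our model charges only for real registers and for reading inputs. Discrete memory is free.

**Contributions:** Our main result is that a variable must be read often if it belongs to a small group in which the function has many algebraically independent derivatives.

- We prove a general inequality between reads, registers and derivatives (Theorem 1).
- We deduce $TS=\Omega(n^3)$ for the determinant and for $\mathrm{tr}(XYZ)$.
- We prove $TS^{d-1}=\Omega_d(N^{2-1/d})$ for a convolution form of degree $d+1$ that has quasi-linear circuits.
- We extend the inequality to decision problems (Theorem 2). Singularity, positive semidefiniteness and linear feasibility all require $TS=\Omega(n^3)$, even with bounded-error coin tossing.

To our knowledge, these are the first polynomial tradeoffs in this model for single-output polynomials of low degree with coefficients in $\{0,\pm1\}$, and for the associated decision problems.

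**Relation with existing work:** The starting point is the lower bound for directional derivatives of Bolte et al. (2023, Theorem 3). They restrict a hypothetical nonsmooth program to an open set where its branches are constant. They then apply reverse-mode differentiation to that program and extract a matrix product. We use the same two steps, but extract a parametrization of Taylor polynomials. This gives unconditional bounds involving memory, a resource for which they prove no bounds.

Charging reads to disjoint groups of variables is the method of Nechiporuk (1966). The closest earlier result is its algebraic version by Kalorkoti (1985), who used transcendence degree to prove that *formulas* for the determinant have size $\Omega(n^3)$. That argument does not apply directly to registers, because between two reads a program can apply a map with arbitrarily many coefficients. Truncating that map at a fixed order removes the difficulty.

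Several other ingredients have precedents:

- Counting Taylor coefficients against superpositions goes back to the thirteenth problem of Hilbert (1902).
- Abelson (1980) used Hessians to bound real-valued communication.
- Aldaz et al. (2000) counted parameters to obtain tradeoffs for univariate polynomials with generic or specially chosen coefficients.
- Goldreich and Tal (2018) used arithmetic progressions to find independent entries in Toeplitz matrices.
- Bürgisser (2004) passed from decision to computation through nearby level sets.

Polynomial tradeoffs for decision problems are known in two other settings: comparison-based programs (Yao, 1994) and uniform algorithms for satisfiability (Fortnow et al., 2005). Circuit lower bounds, such as those of Baur and Strassen (1983), cannot give our bounds, since the functions considered here have smaller circuits when space is unrestricted.

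**Organization of the paper:** Section 2 recalls the facts we need on definable functions, and Section 3 defines programs. Section 4 treats function evaluation and Section 5 treats decision problems. Proofs are in the appendices.

## 2 Definable functions and independent derivatives

Fix an o-minimal expansion of the real field. The reader may take "definable" to mean semi-algebraic. One may also include $\exp$ and $\log$ (Wilkie, 1996). We use two standard facts (van den Dries, 1998; Coste, 2000).

- **(Cell decomposition)** Given $d\ge1$ and finitely many definable sets and functions on $\mathbb R^m$, there is a finite partition of $\mathbb R^m$ into definable cells such that each set is a union of cells and each function is $C^d$ on each cell. Cells are locally closed $C^d$ submanifolds, and those that are not open have measure zero. Each cell is a graph of a continuous function, or a band between such graphs (possibly unbounded), over a cell of a decomposition of $\mathbb R^{m-1}$.
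- **(Limits)** A definable function on $(0,\varepsilon)$ has a limit in $[-\infty,+\infty]$ at $0$.

**Definition 1 (Independent derivatives).** Let $f$ be rational, or analytic on a connected open set, and let $B$ be a set of its variables, called a *block*. We write $\delta_d(f,B)$ for the largest number of partial derivatives of order $d$, taken in the variables of $B$, that are algebraically independent over $\mathbb R$.

The derivatives are regarded as functions of all the variables. An algebraic relation that holds between them on a nonempty open set holds everywhere.

**Example 1.** Let $f=\mathrm{tr}(XYZ)=\sum_{i,j,k}x_{ij}y_{jk}z_{ki}$ for $n\times n$ matrices. Let $B_i$ consist of row $i$ of $X$ and column $i$ of $Z$. Then $\partial^2f/\partial x_{ij}\partial z_{ki}=y_{jk}$, so $\delta_2(f,B_i)=n^2$, although $B_i$ has only $2n$ variables.

## 3 Programs, time and memory

### 3.1 Model of computation

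A *program with $S$ registers* is a finite rooted tree. It has read-only real inputs $x_e$ and real registers $r_1,\dots,r_S$, initially zero. Each inner node is one of the following.

- A **read** $r_i\leftarrow x_e$.
- An **operation** $r_i\leftarrow g(r_1,\dots,r_S)$, where $g$ is any definable function.
- A **test**, which selects one of three children according to the sign of $r_i$.

A leaf returns $r_1$ or, for a decision problem, accepts or rejects. The *time* $T$ is the depth of the tree. For a given run, $q_B$ denotes the number of reads of variables in $B$.

Operations need not be continuous. They may involve real constants, divisions, roots, ReLU or rounding to a bounded range. The position in the tree records all earlier tests, so counters and other discrete data use no registers.

### 3.2 Freezing the branches

Fix $d\geq2$. At each operation node, choose a decomposition of $\mathbb R^S$ into cells on which the operation is $C^d$. At each test node, use the three sets $\{r_i<0\}$, $\{r_i=0\}$ and $\{r_i>0\}$ as cells.

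The *itinerary* of an input is the path it follows, together with the cell containing the register vector at each operation and test. There are finitely many itineraries, and the inputs having a given one form a definable set. Almost every input therefore has a neighborhood on which the itinerary is constant.

**Lemma 1 (Local smoothness).** *Suppose that the itinerary is constant near an input $a$. Delete the tests from its path. Each operation on the path can then be replaced by a $C^d$ function, defined near the register vector it receives at $a$, without changing any register value for inputs near $a$.*

## 4 Time–space complexity of function evaluation

The following proposition says that each read contributes only a few parameters to the Taylor expansion of the output. The amount of computation between reads does not matter.

**Proposition 1 (Parametrization of derivatives).** *Let a program with $S$ registers have a constant itinerary on an open set $\Omega$, and let $F$ be its output there. For every block $B$, there are an integer*
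$$p\le 2^{d+2}\,q_B\,S^{d-1}$$
*and a polynomial map $\Pi$ on $\mathbb R^p$ with the following property. For every $a\in\Omega$, the list of derivatives of $F$ at $a$, of orders $1,\dots,d$ in the variables of $B$, belongs to the image of $\Pi$.*

**Theorem 1 (Reads, registers and derivatives).** *Let $f$ be as in Definition 1 and let $d\ge2$. Suppose that a program with $S$ registers computes $f$ on a nonempty open set $U$. Then, for almost every input in $U$ and every block $B$,*
$$\delta_d(f,B)\le 2^{d+2}\,q_B\,S^{d-1}.\tag{1}$$

We apply this theorem to the determinant, to Example 1, and to two further functions. For $N=K^d$ with $K$ a positive integer, define the convolution form
$$\mathrm{Conv}_d=\sum_{0\le i_1,\dots,i_d<N}z_{i_1+\dots+i_d}\,x^{1}_{i_1}\cdots x^{d}_{i_d}.$$
For any $N$, define the kernel sum
$$\mathrm{Ker}=\sum_{i,j=1}^N e^{u_iv_j}x_iy_j .$$
In both cases, all the displayed variables are inputs.

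**Corollary 1 (Polynomial tradeoffs).** *Every program that computes one of the functions in Table 1 on a nonempty open set satisfies the corresponding bound.*

*Table 1: Consequences of Theorem 1. The bounds are justified in Appendix B.1.*

| Function | Number of inputs | Lower bound |
|---|---|---|
| $\det A$, for $n\ge4$ | $n^2$ | $TS\ge n^3/64$ |
| $\mathrm{tr}(XYZ)$ | $3n^2$ | $TS\ge n^3/16$ |
| $\mathrm{Conv}_d$ | at most $2dN$ | $TS^{d-1}\ge N^{2-1/d}/2^{d+2}$ |
| $\mathrm{Ker}$ | $4N$ | $TS\ge N^2/16$ |

**Consequences:** With a constant number of registers, the complexity of $\mathrm{tr}(XYZ)$ is $\Theta(n^3)$. Fast matrix multiplication gives no asymptotic gain there.

A determinant algorithm running in time $O(n^{3-\gamma})$ needs $\Omega(n^\gamma)$ registers. This holds even if it only has to work near the identity matrix. In particular, an algorithm attaining the recently announced exponent $9/4$ (OpenAI, 2026) needs $n^{3/4-o(1)}$ registers.

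For fixed $d$, the fast Fourier transform evaluates $\mathrm{Conv}_d$ in time $O(N\log N)$. With $S\le N^{1/d^2}$, the time is $\Omega(N^{2-2/d})$. Small memory thus causes an almost quadratic slowdown.

**Remark 1 (Sharpness).** The form $\mathrm{Conv}_d$ can be evaluated in time $O(d^2N^2)$ with a constant number of registers. The sum $\mathrm{Ker}$ can be evaluated with $O(N^2/S)$ reads for $S\le N$, once $S$ exceeds an absolute constant. Hence (1) is optimal up to a constant factor for $d=2$. See Appendix A.1.

**Remark 2 (Other fields and randomness).** The first three bounds also hold for arithmetic straight-line programs over any field. Over the reals, they hold for programs that toss coins. See Appendix A.2.

## 5 On the hardness of decision problems

A program that decides whether $t\ge f(x)$ need not compute $f$. The quantity it tests may vanish to a high order on the graph of $f$, or fail to be smooth there. We show that this does not help.

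**Definition 2 (Detecting a graph).** Let $f$ be rational, with no pole on a nonempty open box $V$. A decision program with inputs $(x,t)$ *detects the graph of $f$ over $V$* if, for every $x\in V$, its answer is nonconstant as a function of $t$ on every neighborhood of $f(x)$.

This covers programs that decide $t=f(x)$, $t>f(x)$ or $t\ge f(x)$.

**Theorem 2 (Decision problems).** *Suppose that a program with $S$ registers detects the graph of $f$ over $V$, and let $d\ge2$. Then it has a run in which every block $B$ of $x$-variables satisfies*
$$\delta_d(f,B)\le 2^{d+3}\,q_B\,(S+1)^{d-1}.\tag{2}$$

**Corollary 2 (Matrix tests and convolution).** *Let $n\ge3$ and $k=\lfloor (n-1)/2\rfloor$. Each of the following problems requires $TS\ge k^3/128$:*

*(i) deciding whether a real $n\times n$ matrix is singular;*

*(ii) deciding whether a symmetric $n\times n$ matrix is positive semidefinite;*

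*(iii) deciding feasibility of $Ay=b$, $c^\top y\ge t$, where $A$ has order $n-1$.*

*Deciding whether $\mathrm{Conv}_d\ge t$ requires $T(S+1)^{d-1}\ge N^{2-1/d}/2^{d+3}$. All these bounds also hold for programs that toss coins and err with probability at most $1/3$ on each input.*

Appending a test shows that computing the rank, or the smallest eigenvalue of a symmetric matrix, also requires $TS=\Omega(n^3)$.

## 6 Conclusion

Over the reals, polynomial time–space tradeoffs do not depend on having many outputs. Algebraically independent derivatives can take their place, both for evaluation and for decision.

The method has two limits. First, it concerns exact computation on real inputs and gives nothing for Boolean branching programs or word RAMs. Second, for rational functions it becomes trivial when $S$ reaches the square root of the input size (Appendix A.3). In particular, we do not know whether a determinant algorithm with $O(n)$ registers must make $n^{2+\Omega(1)}$ reads.

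## A Further comments and technical elements

### A.1 Upper bounds

Let $Q(w)=\prod_{a=1}^d\sum_i x^a_iw^i$, a polynomial of degree at most $D=d(N-1)$. Then $\mathrm{Conv}_d$ is the inner product of $z$ with the coefficient vector of $Q$. Choose distinct nodes $w_0,\dots,w_D$, and let $L_{jl}$ be the coefficients of their Lagrange polynomials. Then
$$\mathrm{Conv}_d=\sum_{j=0}^D Q(w_j)\sum_{l=0}^D L_{jl}z_l .$$
Each term of the outer sum takes $O(dN)$ steps and a constant number of registers.

For $\mathrm{Ker}$, take a structure containing $\exp$. Store $m$ pairs $(u_i,x_i)$ at a time and scan all pairs $(v_j,y_j)$. This uses $2m+O(1)$ registers and at most $2N+2N\lceil N/m\rceil$ reads.

### A.2 Other fields and randomness

Consider a straight-line program with $+,-,\times,/$ over a field $\mathbb K$. Expand it at the generic point, using formal power series in $\xi$ with coefficients in $\mathbb K(x)$. The proof of Proposition 1 applies with "$o(|\xi|^d)$" replaced by "terms of degree greater than $d$". It places the Taylor coefficients in a field generated over $\mathbb K$ by $p$ elements. The derivatives used in the first three cases of Appendix B.1 involve distinct variables, so they are Taylor coefficients. Their independence holds in every characteristic.

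Over the reals, a program that tosses coins within a fixed time bound is a distribution on finitely many deterministic programs. Suppose it returns a rational function $f$ with positive probability at each point of an open set. One of these programs is then correct on a definable set of positive measure. That set has nonempty interior, so Theorem 1 applies.

### A.3 Range of the method

Let $f$ be rational with $N$ inputs. Then $\delta_d(f,B)\le\min(N,|B|^d)$. For (1) to force more than $|B|$ reads, we need both $|B|>S$ and $N>|B|S^{d-1}$. This implies $S<\sqrt N$.

## B Proofs related to Sections 3 and 4

**Proof of Lemma 1.** A $C^d$ function on a $C^d$ submanifold extends locally to a $C^d$ function on an open set. Choose such an extension of each operation from its cell, near the register vector that it receives at $a$.

By induction along the path, the registers are continuous functions of the input near $a$. They therefore stay in the domains of the extensions. They also stay in their cells, where the extensions agree with the original operations. ∎

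**Proof of Proposition 1.** Write $q=q_B$.

If $q<S$, the path reads at most $q$ variables of $B$. At most $dq^d$ of the listed derivatives involve only these variables, and the others vanish. Take the former as parameters. Since $dq^d\le2^{d+2}qS^{d-1}$, this settles the case. Assume from now on that $q\ge S$.

*Step 1: segments.* Cut the path into $J=\lceil q/S\rceil\le 2q/S$ consecutive segments, each with at most $S$ reads from $B$. Let $E_j:\mathbb R^B\to\mathbb R^S$ list the coordinates from $B$ read in segment $j$, padded with zeros. These linear maps depend only on the path.

Fix $a\in\Omega$. Consider inputs $a+\xi$, where $\xi\in\mathbb R^B$ is small and the other variables are fixed. Let $s_j(\xi)$ be the register vector after segment $j$, minus its value at $\xi=0$. By Lemma 1, there are $C^d$ maps $\Phi_j$ from a neighborhood of $0\in\mathbb R^{2S}$ to $\mathbb R^S$, with $\Phi_j(0)=0$, such that
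$$s_0=0,\qquad s_j=\Phi_j(s_{j-1},E_j\xi),\qquad F(a+\xi)-F(a)=s_J[1].$$

*Step 2: truncation.* Write the Taylor polynomial of order $d$ of $\Phi_j$ as $\Phi_j^-+\Phi_j^+$. Here $\Phi_j^-$ contains the terms of degrees $1,\dots,d-1$, and $\Phi_j^+$ is homogeneous of degree $d$. Let $A_j$ be the derivative of $\Phi_j$ at $0$ in its first argument. Define polynomial maps of $\xi$ by
$$\tilde s_0=0,\qquad \tilde s_j=\Phi_j^-(\tilde s_{j-1},E_j\xi).$$
Let $\ell_j$ be the linear part of $\tilde s_j$. Since $d\ge2$, it is also the linear part of $s_j$.

Put $\Delta_j=s_j-\tilde s_j$. We claim that $\Delta_j=O(|\xi|^d)$ and that
$$\Delta_j=A_j\Delta_{j-1}+\Phi_j^+(\ell_{j-1},E_j\xi)+o(|\xi|^d).\tag{3}$$
We have $\Delta_0=0$. If $\Delta_{j-1}=O(|\xi|^d)$, then
$$\Phi_j^-(s_{j-1},E_j\xi)-\Phi_j^-(\tilde s_{j-1},E_j\xi)=A_j\Delta_{j-1}+O(|\xi|^{d+1}).$$
Moreover, replacing $s_{j-1}$ by $\ell_{j-1}$ in $\Phi_j^+$ changes its value by $o(|\xi|^d)$. Together with Taylor's formula, these estimates give (3), and hence $\Delta_j=O(|\xi|^d)$.

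*Step 3: reverse mode.* Define row vectors by the backward recursion
$$\lambda_J=(1,0,\dots,0),\qquad \lambda_{j-1}=\lambda_jA_j .$$
Set $h_j=\lambda_j\Phi_j^+$. This is a single scalar form of degree $d$ in $2S$ variables. Multiply (3) by $\lambda_j$ and sum over $j$. The sum telescopes and gives
$$F(a+\xi)-F(a)=\tilde s_J[1]+\sum_{j=1}^J h_j(\ell_{j-1},E_j\xi)+o(|\xi|^d).\tag{4}$$

*Step 4: counting.* By (4), every derivative of $F$ at $a$ of order $1,\dots,d$ in the variables of $B$ is a polynomial in the coefficients of the $\Phi_j^-$ and the $h_j$. These polynomials depend only on $S$, $d$ and the $E_j$, and not on $a$. They define $\Pi$.

There are at most $(2S)^i$ monomials of degree $i$ in $2S$ variables. Each segment therefore contributes at most
$$S\sum_{i=1}^{d-1}(2S)^i+(2S)^d\le2(2S)^d$$
parameters. Hence $p\le 2J(2S)^d\le2^{d+2}qS^{d-1}$. ∎

**Proof of Theorem 1.** Almost every input in $U$ lies in an open set $\Omega\subset U$ with a constant itinerary. Fix $B$ and apply Proposition 1.

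Any $p+1$ coordinates of $\Pi$ are polynomials in $p$ variables, so they satisfy a nonzero polynomial relation. The corresponding derivatives of $f$ satisfy the same relation on $\Omega$, and hence everywhere. Thus $\delta_d(f,B)\le p$. ∎

### B.1 Justification of Table 1

In each case, fix a run for which (1) holds for all blocks. For disjoint blocks, the numbers $q_B$ sum to at most $T$.

**Case 1 (Determinant).** Partition the entries into the $n$ cyclic diagonals. A column permutation takes any of them to the main diagonal $B$, so it suffices to consider $B$. With $C=A^{-1}$, Jacobi's identity gives, for $i<j$,
$$\frac{\partial^2\det A}{\partial a_{ii}\partial a_{jj}}=\det A\cdot m_{ij},\qquad m_{ij}=c_{ii}c_{jj}-c_{ij}c_{ji}.$$
The $n^2$ entries of $C$ are algebraically independent. They can all be recovered rationally from the $m_{ij}$ and the $n(n+1)/2$ entries of $C$ on or below the diagonal. The $n(n-1)/2$ functions $m_{ij}$ are therefore algebraically independent.

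They belong to the field generated by the displayed derivatives and $\det A$. For $n\ge4$, it follows that
$$\delta_2(\det,B)\ge \frac{n(n-1)}2-1\ge\frac{n^2}4.$$
Each of the $n$ diagonals thus requires at least $n^2/(64S)$ reads.

**Case 2 (Triple product).** The $n$ blocks of Example 1 are disjoint. Each requires at least $n^2/(16S)$ reads.

**Case 3 (Convolution).** Write the indices $0\le i<N=K^d$ in base $K$. Group the variables of $x^a$ according to all their digits except the $a$-th. This gives $N/K$ groups, each with an index set
$$\{u+K^{a-1}v:0\le v<K\}.$$
For each $a$, choose a group that is read least often, with offset $u_a$. The union $B$ of the chosen groups satisfies $q_B\le TK/N$.

Differentiating once in each of the $d$ groups gives the variable $z_l$ with
$$l=\sum_a u_a+\sum_a K^{a-1}v_a .$$
These $N$ indices are distinct, so $\delta_d(\mathrm{Conv}_d,B)\ge N$. Inequality (1) gives
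$$N\le2^{d+2}\,(TK/N)\,S^{d-1},$$
which is the stated bound.

**Case 4 (Kernel sum).** Let $B$ contain all the $x_i$ and $y_j$. The mixed second derivatives are the functions $e^{u_iv_j}$. Distinct monomials in these functions are exponentials of distinct bilinear forms.

On a generic line through the origin, finitely many such monomials restrict to functions $e^{\gamma s^2}$ with distinct values of $\gamma$. They are therefore linearly independent. Hence $\delta_2(\mathrm{Ker},B)=N^2$, and (1) gives $TS\ge N^2/16$. ∎

## C Proofs of Section 5

A *strip* is a set $V\times(0,\varepsilon)$, where $V$ is a nonempty open box and $\varepsilon>0$. To *shrink* it is to replace $V$ by a smaller box and to decrease $\varepsilon$. We use Lemmas 2 and 3, which are proved in Appendix C.3.

### C.1 Proof of the main result

**Proof of Theorem 2.**

*Step 1: two itineraries.* Use the coordinates $(x,u)$ given by $t=f(x)+u$. By cell decomposition and Lemma 2, we may shrink $V$ and choose $\varepsilon$ so that the itinerary is constant on each of the sets
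$$V\times\{0\},\qquad V\times(0,\varepsilon),\qquad V\times(-\varepsilon,0).$$
By Definition 2, the three answers are not all equal. One side therefore has an itinerary different from that of $V\times\{0\}$. We treat the upper side. The other case follows by writing $t=f(x)-u$ instead.

We prove (2) for the itinerary of this strip. Its choice does not depend on $B$.

*Step 2: a function that vanishes at the graph.* Let $\nu$ be the first node at which the two itineraries use different cells. Let $\mathcal C$ be the cell used by the strip, and let $y(x,u)$ be the register vector on reaching $\nu$.

Before $\nu$, both itineraries use the same cells, and each operation is continuous on its cell. Induction along the path gives
$$y(x,u)\to y(x,0)\qquad\text{as }u\downarrow0.$$
Thus $y(x,0)$ lies in $Z=\overline{\mathcal C}\setminus\mathcal C$. This set is definable, disjoint from $\mathcal C$, and closed because $\mathcal C$ is locally closed. On the strip, define
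$$g(x,t)=G(x,u)=\operatorname{dist}\big(y(x,u),Z\big).$$
Then $G>0$, and $G(x,u)\to0$ as $u\downarrow0$ for every $x\in V$.

The function $g$ is computed on the strip by a program $P'$ with $S+1$ registers. It first stores $t$ in the extra register. It then follows the path to $\nu$, omitting the tests and using the stored copy of $t$. Finally, it applies the definable operation $\operatorname{dist}(\cdot,Z)$. This program makes at most $q_B+1$ reads from $B\cup\{t\}$.

*Step 3: level sets.* Shrink the strip so that $P'$ has a constant itinerary on it. Then $g$ is $C^d$ there. Shrink again so that $\partial_uG$ has a constant sign. This sign is positive, since $G$ is positive and tends to $0$.

After shrinking $V$, there is $c_0>0$ such that $G(x,\varepsilon/2)\ge c_0$ on $V$. For $0<c<c_0$, the equation $G(x,u)=c$ has a unique solution $u=\varphi(x,c)\in(0,\varepsilon/2)$. The function $\varphi$ is definable, and it is $C^d$ by the implicit function theorem. It tends to $0$ as $c\downarrow0$, because $G(x,\cdot)$ is positive and increasing.

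Put $f_c=f+\varphi(\cdot,c)$, so that
$$g(x,f_c(x))=c.\tag{5}$$
By Lemma 3, after shrinking $V$ once more, the derivatives of $f_c$ up to order $d$ converge pointwise on $V$ to those of $f$.

*Step 4: counting.* If $q_B=0$, then $g$ is locally independent of the variables of $B$. So is $f_c$. Passing to the limit gives $\delta_d(f,B)=0$, and (2) holds.

Suppose now that $q_B\ge1$. Apply Proposition 1 to $P'$ and the block $B\cup\{t\}$. The derivatives of $g$ of orders $1,\dots,d$ in this block are given by a fixed polynomial map of
$$p\le2^{d+2}(q_B+1)(S+1)^{d-1}\le2^{d+3}q_B(S+1)^{d-1}$$
parameters.

Differentiate (5) in the variables of $B$. Each derivative of $f_c$ of order $d$ is a universal polynomial in those derivatives of $g$, divided by a power of $\partial_tg\ne0$. It is therefore a fixed rational function of the $p$ parameters.

Any $p+1$ of these derivatives of $f_c$ thus satisfy a nonzero polynomial relation that depends on neither $x$ nor $c$. Letting $c\downarrow0$ gives the same relation for the derivatives of $f$ on $V$. Hence $\delta_d(f,B)\le p$. ∎

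### C.2 Proof of Corollary 2

*Reduction to a graph.* Let $A$ be symmetric of order $n-1$, with its entries on and above the diagonal as variables. Set
$$M=\begin{pmatrix}A&b\\ b^\top&t\end{pmatrix},\qquad f(A,b)=b^\top A^{-1}b.$$
Take a box $V$ on which $A$ is positive definite. On this box:

- $M$ is singular exactly when $t=f$;
- $M$ is positive semidefinite exactly when $t\ge f$;
- the system $Ay=b$, $b^\top y\ge t$ is feasible exactly when $t\le f$.

A program for any of (i)–(iii) therefore detects the graph of $f$, after we redirect the reads of repeated entries to a single variable.

*Blocks.* Partition the edges of the complete bipartite graph between $\{1,\dots,k\}$ and $\{k+1,\dots,2k\}$ into $k$ perfect matchings. Each matching defines a block $B$ of $k$ off-diagonal entries of $A$. These blocks are disjoint.

Write $C=A^{-1}$ and $v=Cb$. For an edge $e=\{i,j\}$, let $w_e$ be the vector with $v_j$ in position $i$, $v_i$ in position $j$, and zeros elsewhere. Direct differentiation gives
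$$\partial_e\partial_{e'}f=2\,w_e^\top Cw_{e'} .$$
Choose $b$ so that $v$ is the all-ones vector. The vectors $w_e$, for $e\in B$, are then nonzero with disjoint supports. They form a fixed matrix $W$ of rank $k$.

As $C$ ranges over the invertible symmetric matrices, $2W^\top CW$ fills a nonempty open set of symmetric $k\times k$ matrices. Hence $\delta_2(f,B)=k(k+1)/2$. By (2), and since $S+1\le2S$,
$$q_B\ge\frac{k(k+1)}{128\,S}.$$
Summing over the $k$ blocks proves (i)–(iii). For $\mathrm{Conv}_d$, choose the block as in Case 3 of Appendix B.1 and use (2) in place of (1).

*Coin tosses.* A randomized program is a distribution on finitely many deterministic programs. Shrink the three sets of Step 1 so that each of these programs has a constant itinerary on each set.

The correct answers on the three sets are not all equal. Since the error is at most $1/3$, the three acceptance probabilities are not all equal either. At least one deterministic program therefore gives different answers on two of the sets. It detects the graph, and Theorem 2 applies to it. ∎

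### C.3 Additional lemmas

**Lemma 2.** *If a strip is partitioned into finitely many definable sets, then one of them contains a smaller strip. Every definable function on a strip is $C^d$ on some smaller strip.*

**Proof.** Take a cell decomposition compatible with the strip and with the given sets or function. Choose an open cell $D\subset V$ of the induced decomposition of the base. The lowest cell of the strip over $D$ has the form
$$\{(x,u):x\in D,\ 0<u<\psi(x)\},$$
with $\psi$ continuous and positive. Choose an open box with compact closure in $D$. On it, $\psi$ is bounded below by a positive constant. ∎

**Lemma 3.** *Let $\varphi$ be definable on a strip, with $\varphi(x,c)\to0$ as $c\downarrow0$ for every $x$. Then, on some smaller strip, $\varphi$ is $C^d$ and all its derivatives in $x$ of order at most $d$ tend pointwise to $0$ as $c\downarrow0$.*

**Proof.** By Lemma 2, we may assume that $\varphi$ is $C^d$. It suffices to treat one first derivative $\psi=\partial_{x_i}\varphi$. The argument can then be repeated for each of the finitely many derivatives, shrinking the strip each time.

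The limit $L(x)=\lim_{c\downarrow0}\psi(x,c)$ exists in $[-\infty,+\infty]$ and is definable. Shrink $V$ so that its sign is constant.

Suppose that $L>0$. By cell decomposition, we may assume that $\min(L,1)$ is continuous. After shrinking again, we have $L\ge2\gamma$ on $V$ for some $\gamma>0$. The set $\{\psi\le\gamma\}$ then contains no strip, so by Lemma 2 we have $\psi>\gamma$ on a strip.

Fix $x$ and $h>0$ such that the segment from $x$ to $x+he_i$ lies in the base of this strip. For all small $c$,
$$\varphi(x+he_i,c)-\varphi(x,c)\ge\gamma h .$$
This contradicts $\varphi\to0$. The case $L<0$ is symmetric, so $L=0$. ∎
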